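\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=2.6cm]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{{\rm e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\m}{\mathsf m}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title[Soliton resolution and a universal blow-up rate]{Soliton resolution and a universal blow-up rate for a 2D semilinear heat equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study the energy critical heat equation $\partial_tu-\Delta u=u(\e^{u^2}-1)$ in the plane. First, we prove soliton resolution in continuous time, with no assumption of symmetry, sign or size: every solution bounded in $H^1(\R^2)$ is asymptotically the sum of a fixed function and finitely many separated Moser functions, each of energy $2\pi$. Next, we show that finite time blow-up with bounded $H^1$ norm does occur, and only for sign-changing solutions. Lastly, we prove that a radial solution of this kind either obeys the universal law $(T-t)\|u(t)\|_{L^\infty}^2\to\frac14\e^{1+c_E}$, where $c_E$ is Euler's constant, or grows faster than $(T-t)^{-\beta}$ for every $\beta<1$. The universal law holds whenever the solution changes sign only once, and such solutions exist.
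\end{abstract}
\maketitle

\section{Introduction}
This paper concerns the Cauchy problem
\begin{equation}\label{gen}
\partial_tu-\Delta u=f(u)\quad\mbox{in }\R^d,\qquad u(0)=u_0,
\end{equation}
when $f$ is focusing and has the fastest growth that the energy space can support. The equation is a gradient flow, and a central question is how a solution that stays bounded in the energy space can fail to converge. Finite time blow-up with bounded energy norm will be said to be of \emph{type II}. What is known depends strongly on the dimension.

\medskip
{\sc The case $d\ge3$, $f(u)=|u|^{\frac4{d-2}}u$:} Compactness is lost through rescaled stationary solutions. Type II blow-up was predicted by Filippas-Herrero-Vel\'azquez \cite{FHV} and first constructed by Schweyer \cite{Sch}; see also \cite{DMW}. Wang-Wei \cite{WW} excluded it for nonnegative solutions when $d\ge7$. Aryan \cite{Ar1,Ar2} proved soliton resolution for radial solutions and for nonnegative ones. For general solutions he obtained a decomposition whose profiles may depend on the sequence of times, as Jendrej-Lawrie-Schlag \cite{JLS} had done for the harmonic map flow. For $d=3,4,5$, Kim \cite{Kim} showed that radial type II solutions carry exactly one bubble, leaving open the possible rates.

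\medskip
{\sc The case $d=2$:} The critical growth is given by the Moser-Trudinger inequality, and the model problem is
\begin{equation}\label{eq}
\partial_tu-\Delta u=f(u):=u(\e^{u^2}-1)\quad\mbox{in }\R^2,\qquad u(0)=u_0\in H^1(\R^2).
\end{equation}
Ibrahim-Jrad-Majdoub-Saanouni \cite{IJMS} proved that \eqref{eq} is locally well posed in $H^1$ and that solutions with negative energy blow up. Most later work deals with singular data just outside $H^1$ \cite{IRT,IKNW,FIRT}. For a variant with a mass term, the dynamics below the ground state energy was described in \cite{IRST}. On the stationary side, Druet \cite{Dr} proved energy quantization for positive solutions; see also \cite{AS,DT}, and \cite{MTV} for clusters of bubbles in sign-changing solutions. Lamm-Robert-Struwe \cite{LRS} obtained quantization along a sequence of times for positive solutions of a different, nonlocal flow. We know of no published construction or description of type II blow-up for \eqref{eq}.

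\medskip
The higher dimensional methods do not apply to \eqref{eq}. There is no scaling, and no stationary solution in $H^1$ except zero. A bound in $H^1$ does not control the potential energy. The profiles responsible for the lack of compactness form an infinite dimensional family \cite{BMM}, and they are not rigid even for Palais-Smale sequences \cite{CT}. Finally, their energy is spread over an unbounded number of dyadic scales, which evolve at very different speeds.

We show that the flow nevertheless selects a single profile, the function used by Moser \cite{Mo} to prove that his inequality is sharp. This gives a resolution with an explicit profile for all bounded solutions. We then show that type II blow-up occurs, and that in its simplest form both the exponent and the constant of the blow-up rate are independent of the data.

The results are stated in Section 2, and Section 3 collects known tools. Section 4 studies functions that almost solve the stationary equation. Sections 5, 6 and 7 contain the proofs of the three theorems.

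We write $\|\cdot\|_p$ for the norm of $L^p(\R^2)$, $B(x,r)$ for a disc, $B_r=B(0,r)$, and $\bar v(x,r)$ for the mean of $v$ on $\partial B(x,r)$. The notation $X\lesssim Y$ means $X\le CY$, and $X\sim Y$ means $X/Y\to1$.

\section{Main results}
Throughout, $u\in\mathcal C([0,T);H^1)$ is the maximal solution of \eqref{eq}. The energy is
$$J(u)=\frac12\|\nabla u\|_2^2-\int_{\R^2}F(u)\,dx,\qquad F(u)=\frac12(\e^{u^2}-1-u^2).$$
The Moser function of height $\ga\in\R\setminus\{0\}$ is
$$\m_\ga(x)=\ga\min\Big\{1,\frac2{\ga^2}\log_+\frac1{|x|}\Big\},\qquad\|\nabla\m_\ga\|_2^2=4\pi.$$
Our first result is the soliton resolution for \eqref{eq}.

\begin{thm}\label{Res}
Assume either that $T<\infty$ and $\liminf_{t\to T}\|u(t)\|_{H^1}<\infty$, or that $T=\infty$ and $\sup_t\|u(t)\|_{H^1}<\infty$. Then there exist $u^*\in H^1$, an integer $n\ge0$, points $\xi_i(t)$ and heights $\ga_i(t)$ with $|\ga_i(t)|\to\infty$ such that, as $t\to T$,
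\begin{equation}\label{dec}
\Big\|\nabla\Big(u(t)-u^*-\sum_{i=1}^n\m_{\ga_i(t)}(\cdot-\xi_i(t))\Big)\Big\|_2+\sum_{i\ne j}\frac1{\ga_i(t)^2}\log_+\frac1{|\xi_i(t)-\xi_j(t)|}\to0
\end{equation}
and $J(u(t))\to J(u^*)+2\pi n$. Moreover:
\begin{enumerate}
\item[1)] If $T=\infty$, then $u^*=0$.
\item[2)] If $T<\infty$, then $n\ge1$ and $u(t)\to u^*$ in $L^2$. The points $\xi_i(t)$ converge, and away from their limits $u$ is bounded and smooth up to time $T$. Also
$$\ga_i(t)^2/|\log(T-t)|\to\infty,\qquad\|u(t)\|_\infty\sim\max_i|\ga_i(t)|.$$
\end{enumerate}
\end{thm}

The second term in \eqref{dec} shows that no bubble sits on top of another, so there are no bubble towers. The next theorem shows that case 2) is not empty.

\begin{thm}\label{Ex}
\begin{enumerate}
\item[1)] There is a segment in $H^1\cap L^\infty$ such that every continuous path uniformly close to it contains a datum whose solution undergoes type II blow-up. There are such data which are radial, belong to $\mathcal C_c^\infty(\R^2)$ and change sign exactly once.
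\item[2)] If $u_0\ge0$ and $T<\infty$, then $\|u(t)\|_{H^1}\to\infty$ as $t\to T$.
\end{enumerate}
\end{thm}

Our last result gives the rate. Let $c_E=0.577\ldots$ be Euler's constant.

\begin{thm}\label{Rate}
Let $u$ be a radial type II solution. Then \eqref{dec} holds with $n=1$, $\xi_1=0$ and $\ga_1(t)=u(t,0)$. Either
\begin{equation}\label{law}
\lim_{t\to T}\,(T-t)\|u(t)\|_\infty^2=\tfrac14\,\e^{1+c_E},
\end{equation}
or $(T-t)^\beta\|u(t)\|_\infty\to\infty$ for every $\beta<1$. If $u_0$ is bounded, continuous and changes sign only once, then \eqref{law} holds.
\end{thm}

\begin{rem}
By Theorems \ref{Ex} and \ref{Rate}, the law \eqref{law} is attained by smooth compactly supported data. We do not know whether the second alternative occurs, and we do not determine the rates of non-radial solutions.
\end{rem}

To prove Theorem \ref{Res}, we do not look for one good sequence of times. Given any time $t$ near $T$ and any small scale $\rho$, we go back by about $\rho^2$ to a time at which the solution is almost stationary at that scale. Once we know that the potential energy does not concentrate, this yields an exact relation, at time $t$, between the energy in a disc and the mean of $u(t)$ on its boundary. Only sums of Moser functions satisfy this relation at all scales.

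Theorem \ref{Ex} is obtained by a mountain pass argument. For Theorem \ref{Rate}, the point is that a bubble of height $1/a$ acts on the rest of the solution as a point source, subject to the nonlinear condition $u\approx a\log\frac{4a^2}{\e|x|^2}$. Unlike \eqref{eq}, this limit problem has a scaling, and \eqref{law} comes from its self-similar solution.

\section{Background material}
We use the Moser-Trudinger inequality in the following form \cite{AT}.
\begin{prop}\label{MT}
If $\alpha<4\pi$ and $\|\nabla v\|_2\le1$, then $\int(\e^{\alpha v^2}-1)\le C_\alpha\|v\|_2^2$. Consequently $\e^{\alpha v^2}-1\in L^1$ for all $\alpha>0$ and $v\in H^1$.
\end{prop}

By \cite{IJMS}, \eqref{eq} has a unique maximal solution in $\mathcal C([0,T);H^1)$. By parabolic regularity, for $0<t<T$ it is smooth and bounded, and $u(t)\in H^2$. It depends continuously on data in $H^1\cap L^\infty$. With $e(u)=\frac12|\nabla u|^2-F(u)$, and for bounded Lipschitz $\chi$,
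\begin{equation}\label{loc}
\int\chi\,e(u(t))-\int\chi\,e(u(t'))=-\int_{t'}^t\!\int\big(\chi\,(\partial_tu)^2+\partial_tu\,\nabla u\cdot\nabla\chi\big).
\end{equation}
In particular $D(t',t):=\int_{t'}^t\|\partial_tu\|_2^2=J(u(t'))-J(u(t))$. Hardy's inequality gives
\begin{equation}\label{hardy}
\int_0^{t-t'}g_t(\sigma)^2d\sigma\le9D(t',t),\qquad g_t(\sigma):=\|\partial_tu(t-\sigma)\|_2+\frac1\sigma\int_{t-\sigma}^t\|\partial_tu\|_2.
\end{equation}
Note that $\|u(t)-u(t-\sigma)\|_2\le\sigma g_t(\sigma)$. A stationary solution $v\in H^1$ satisfies Pohozaev's identity $\int F(v)=0$, so it is zero.

For $v\in H^1$ and $r<R$, the Cauchy-Schwarz and trace inequalities give
\begin{gather}
|\bar v(x,r)-\bar v(x,R)|^2\le\frac1{2\pi}\log\frac Rr\int_{B(x,R)\setminus B(x,r)}|\nabla v|^2,\label{cap}\\
|\bar v(x,r)|\lesssim r^{-1}\|v\|_2+\|\nabla v\|_2.\label{trace}
\end{gather}
Hence $|\bar v(x,r)|\lesssim\|v\|_{H^1}|\log r|^{1/2}$ for $r\le\frac12$. By density,
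\begin{equation}\label{small}
\sup_x|\bar v_k(x,r_k)|=o(|\log r_k|^{1/2})\quad\mbox{if $r_k\to0$ and $v_k$ converges in $H^1$.}
\end{equation}
Means over circles or discs of comparable size and position differ by $O(\|\nabla v\|_2)$. We also use Green's formula
\begin{equation}\label{green}
\bar v(x,r)=v(x)+\frac1{2\pi}\int\log_+\frac r{|x-y|}\,\Delta v(y)\,dy.
\end{equation}

\begin{thm}[\cite{CL}]\label{ChenLi}
Every solution of $-\Delta V=8\e^V$ in $\R^2$ with $\int\e^V<\infty$ has the form $U(\mu(y-y_0))+2\log\mu$, where $U(y)=-2\log(1+|y|^2)$.
\end{thm}
Direct computation gives
\begin{equation}\label{mom}
\int\e^U=\pi,\qquad\int U\e^U=-2\pi,\qquad\int\e^U\log|y|\,dy=0.
\end{equation}
The last two tools are only needed in Section 7.

\begin{prop}[\cite{An,CP}]\label{zero}
Let $v$ be a radial classical solution of $\partial_tv-\Delta v=qv$, with $q$ radial and bounded on compact time intervals. As long as $v(t,r_0)\ne0$, the number of zeros of $v(t)$ in $[0,r_0]$ is finite after the initial time and nonincreasing. It drops across each time at which there is a multiple zero or a zero at $r=0$. For bounded solutions on $\R^2$, the number of sign changes on $[0,\infty)$ is nonincreasing.
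\end{prop}

\begin{thm}[\cite{ESS}]\label{back}
Let $v$ be bounded and satisfy $|\partial_tv-\Delta v|\le C|v|$ on $[t_0,T]\times\{|x|>r\}$. If $v(T)=0$ on $\{|x|>r\}$, then $v$ vanishes on this whole set.
\end{thm}

\section{Almost stationary functions}
In this section $u_k$ is a sequence of functions of $x$ alone.

\begin{prop}\label{ell}
Let $u_k\in H^2(\R^2)$ satisfy $\|\nabla u_k\|_2^2\le M$ and $-\Delta u_k=f(u_k)+h_k$. Let $\rho_k\to0$, $L_k=|\log\rho_k|$, $b_k=\bar u_k(0,\rho_k)$, and assume that
$$\rho_k\|h_k\|_2\to0,\qquad b_k^2/(2L_k)\to\theta<1.$$
Along a subsequence there are $n\ge0$ points $x_{i,k}$, with $x_{i,k}/\rho_k\to y_i\in\R^2$ and with heights $\ga_{i,k}=u_k(x_{i,k})\to\pm\infty$, such that:
\begin{enumerate}
\item[1)] $u_k(\rho_k\cdot)-b_k\to0$ in $L^2_{loc}$ and locally uniformly off $\{y_1,\dots,y_n\}$, and
\begin{equation}\label{match}
b_k=2L_k/\ga_{i,k}+o(1)\quad\mbox{for each }i.
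\end{equation}
\item[2)] The images of $u_kf(u_k)dx$ and $|\nabla u_k|^2dx$ under $x\mapsto x/\rho_k$ converge vaguely to $4\pi\sum\delta_{y_i}$ and $4\pi(1-\theta)\sum\delta_{y_i}$ respectively.
\item[3)] If $\theta>0$ and $\rho_kL_k\|h_k\|_2\to0$, then $n\le1$.
\end{enumerate}
\end{prop}

The $y_i$ need not be distinct. The selection of bubbles and the study of a single neck follow the scheme of \cite{AS,Dr,DT}, where positive solutions are treated. Here we must allow both signs, a forcing term and a large background $b_k$. We drop the index $k$, pass to subsequences freely, and write $f,F$ for $f(u),F(u)$.

\subsection{Selection of the bubbles}
Fix $\theta<\theta'<\theta''<1$ and let $g={\rm sgn}(u)(|u|-\sqrt{2\theta'L})_+$. For fixed $R$ and large $k$ we have $|g|\le|u-b_R|$, where $b_R$ is the mean of $u$ on $B_{2R\rho}$. Test the equation with $\chi^2g$, where $\chi$ is a cutoff between $B_{R\rho}$ and $B_{2R\rho}$. Poincar\'e's inequality gives $\int_{B_{R\rho}}gf\le CM+o(1)$. Where $u^2\ge2\theta''L$ we have $uf\lesssim gf$, and elsewhere $\rho^2uf=o(1)$. Hence
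\begin{equation}\label{mass}
\limsup\int_{B_{R\rho}}uf\le C,\quad\mbox{with $C$ independent of $R$.}
\end{equation}
Separating the set where $u^2\le|\log r|$, we deduce
\begin{equation}\label{flux}
\int_{B_{R\rho}\cap B(x,r)}|f|\lesssim|\log r|^{-1/2},\qquad r\le\tfrac12.
\end{equation}
So any weak limit of $u(\rho\cdot)-b$ is harmonic in $\R^2$, with finite Dirichlet integral and mean zero on the unit circle. Thus $u(\rho\cdot)-b\to0$ weakly in $H^1_{loc}$ and strongly in $L^2_{loc}$.

Suppose that some points $x_i$ have been chosen (none at first), and put
$$d(x)=\min\{\rho,\min_i|x-x_i|\},\qquad\Lambda=|u|\e^{u^2/2}.$$
Suppose that $d(x)\Lambda(x)\to\infty$ for some $x=O(\rho)$. Let $x'$ maximize $(d(x)/2-|x'-x|)\Lambda(x')$, and set $\ga=u(x')$, $\la=2/\Lambda(x')$. Say $\ga>0$. Then $d(x')/\la\to\infty$, and $\Lambda\le2\Lambda(x')$ on a disc about $x'$ of radius $\gg\la$. On that disc $|u|\le\ga+1/\ga$. The Laplacian of $u(x'+\la\cdot)-\ga$ tends to $0$ in $L^2_{loc}$, so this function tends to $0$ locally uniformly by Harnack's inequality. Since $\la\le\rho$, we have $|b|\le(\sqrt\theta+o(1))\ga$. Now \eqref{cap} gives
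\begin{equation}\label{deep}
\log(\rho/\la)\ge2c\ga^2,\qquad c:=\min\Big\{\frac18,\frac{\pi(1-\sqrt\theta)^2}{2M}\Big\}.
\end{equation}
In particular $\ga\la\|h\|_2\to0$. By Harnack's inequality again, $2\ga(u(x'+\la\cdot)-\ga)$ converges locally uniformly to a solution of $-\Delta V=8\e^V$, and $\int\e^V<\infty$ by \eqref{mass}. By Theorem \ref{ChenLi}, after moving $x'$ by $O(\la)$ we obtain a new point $x_i$ such that, with $\ga_i=u(x_i)$ and $\la_i=2|\ga_i|^{-1}\e^{-\ga_i^2/2}$,
\begin{equation}\label{bub}
U_i(y):=2\ga_i\big(u(x_i+\la_iy)-\ga_i\big)\to U(y)\quad\mbox{locally uniformly.}
\end{equation}
Inequality \eqref{deep} holds for $\ga_i,\la_i$. The new point is at distance $\gg\la_i$ from each earlier $x_j$. It is then also at distance $\gg\la_j$, since otherwise $\la_i$ and $\la_j$ would be comparable.

Each point contributes $4\pi$ to \eqref{mass}, so the process stops after $n$ steps. Then
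\begin{equation}\label{weak}
d(x)^2\,uf\le C_R\quad\mbox{in }B_{R\rho},\mbox{ for every }R.
\end{equation}
The statement is unchanged when $\rho$ is multiplied by an arbitrarily large constant. So we may assume that all $x_i$ lie in $B_\rho$, and it is enough to argue in $B_{2\rho}$.

\subsection{Two general estimates}
Let $B=B_{8\rho}$ and write $u=\frac1{2\pi}\int_B\log\frac\rho{|\cdot-y|}f\,dy+H$. Then $-\Delta H=h$ in $B$. By \eqref{flux} and interior estimates,
\begin{equation}\label{H}
H(\rho\cdot)-b\to0\quad\mbox{in }H^2(B_7).
\end{equation}

\begin{lem}\label{osc}
There is a function $\omega(r)=C|\log r|^{-1/2}+o(1)(r/\rho)^{1/2}$ such that, for $x\in B_{3\rho}$ and $|x-x'|\le r\le r'\le2r\le2\rho$,
$$|\bar u(x,r)-\bar u(x',r')|\le\omega(r),\qquad|u(x)-\bar u(x,d(x)/2)|\le\omega(d(x)).$$
In particular $|u(x)-\bar u(x_i,d(x))|\lesssim\omega(d(x))$ if $d(x)=|x-x_i|$.
\end{lem}
\begin{proof}[Proof of Lemma \ref{osc}]
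The two circle means of $\log|\cdot-y|$ differ by at most $C\min\{1,r/|x-y|\}$. The first bound follows by summing \eqref{flux} over dyadic annuli and using \eqref{H} with $H^2\subset\mathcal C^{1/2}$. The second follows from \eqref{green}, since \eqref{weak} gives $|f|\lesssim d(x)^{-2}|\log d(x)|^{-1/2}$ on $B(x,d(x)/2)$.
\end{proof}

The next lemma is Pohozaev's identity, symmetrized as is customary for the Keller-Segel system.

\begin{lem}\label{poh}
Let $x_0\in B_\rho$, $r\le\rho$, $D_r=B(x_0,r)$ and $I=\int_{B\setminus D_r}\frac{r|f|}{|x-x_0|}$. Then
\begin{equation}\label{poh1}
\Big|8\pi\int_{D_r}F-\Big(\int_{D_r}f\Big)^2\Big|\lesssim\int_{D_{2r}\setminus D_r}F+\Big(I+\big(\tfrac r\rho\big)^{3/4}\Big)\int_{D_{2r}}|f|+o\big(\tfrac r\rho\big).
\end{equation}
In particular, assume that $|\ga|\to\infty$, $r/\rho=O(\ga^{-2})$, $\ga I\to0$, and
\begin{equation}\label{same}
\ga f-uf\to0,\qquad2\ga^2F-uf\to0
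\end{equation}
in $L^1(D_{2r})$. Then $\lim\int_{D_r}uf\in\{0,4\pi\}$.
\end{lem}
\begin{proof}[Proof of Lemma \ref{poh}]
Let $X=(x-x_0)\chi$, with $\chi$ a cutoff between $D_r$ and $D_{2r}$. Since $\int F\,{\rm div}X=-\int fX\cdot\nabla u$,
$$\int F\,{\rm div}X=\frac1{4\pi}\int_B\int_B\frac{(X(x)-X(y))\cdot(x-y)}{|x-y|^2}f(u(x))f(u(y))\,dx\,dy-\int fX\cdot\nabla H.$$
The kernel equals $1$ on $D_r\times D_r$, vanishes if both points are outside $D_{2r}$, and is bounded by $Cr/\max\{|x-x_0|,|y-x_0|\}$. Let $p$ be the mean of $\nabla H$ on $D_{2r}$. By \eqref{H} and $H^1\subset L^8$, we have $r|p|\lesssim(r/\rho)^{3/4}$. Writing $f=-\Delta u-h$ and using Poincar\'e's inequality,
$$\Big|\int fX\cdot(\nabla H-p)\Big|\lesssim(\|\nabla u\|_2+r\|h\|_2)\,r\|D^2H\|_{L^2(D_{2r})}=o(r/\rho).$$
This proves \eqref{poh1}. Multiplying it by $\ga^2$, we find that $\nu=\lim\int_{D_r}uf$ satisfies $4\pi\nu=\nu^2$.
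\end{proof}

\subsection{The core of a bubble}\label{core}
Set
$$d_i=\min\{\rho,\min_{j\ne i}|x_i-x_j|\},\qquad r_i=\min\{d_i/4,\la_i\e^{c\ga_i^2}\}.$$
The \emph{cores} $C_i=B(x_i,r_i)$ are disjoint. Fix $i$, write $\ga,\la$ for $\ga_i,\la_i$, assume $\ga>0$, and let $x=x_i+\la y$. We claim that on $C_i$
\begin{equation}\label{decay}
u\ge\ga/2,\qquad|U_i|\lesssim\log(2+|y|),\qquad\la^2\ga f\lesssim(1+|y|)^{-3}.
\end{equation}
Let $\alpha(r)=\frac\ga{4\pi}\int_{B(x_i,r)}f$. By \eqref{bub}, $\alpha(R\la)\to R^2/(1+R^2)$. By \eqref{deep}, $\omega\lesssim1/\ga$ on $(0,r_i]$ and $r_i\|h\|_2\le\e^{-c\ga^2}$. Therefore, as long as $|\alpha-1|\le\frac1{20}$ on $[R\la,r]$, \eqref{green} and Lemma \ref{osc} give
$$-4.2\log|y|-C\le U_i\le-3.8\log|y|+C,\qquad R\le|y|\le r/\la,$$
with $C$ independent of $R$. Since $\log|y|\le\ga^2/8$, this implies $u\ge\ga/2$ and
$$u^2-\ga^2=U_i\big(1+U_i/(4\ga^2)\big)\le-3\log|y|+C.$$
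So $\alpha$ varies by at most $C/R$ on $[R\la,r]$. For large $R$ a continuity argument gives \eqref{decay}.

Let $a_i=\frac1{4\pi}\int_{C_i}f$. By dominated convergence and \eqref{mom},
\begin{equation}\label{first}
a_i\sim\ga^{-1},\qquad\int_{C_i}uf\to4\pi,\qquad\int_{C_i}f\log|y|\,dx=o(\ga^{-1}),
\end{equation}
and \eqref{same} holds in $L^1(C_i)$.

If $r_i\ge\la\ga^{20}$, we can say more. Apply \eqref{poh1} with $r=\la\ga^{10}$. Since $2F=f/u-u^2$, we get $4\pi a_i^2=\int_{C_i}f/u+O(\ga^{-10})$. Insert $1/u=1/\ga-U_i/(2\ga^2u)$ and use \eqref{decay} and \eqref{mom}. The result is
\begin{equation}\label{fine}
a_i=\ga^{-1}+(1+o(1))\ga^{-3}.
\end{equation}
(For exact radial solutions such expansions are known; see \cite{AP,MM,Maj}.)

For $s\ge\la$ we have $\big|\log_+\frac s{\la|y|}-\log\frac s\la\big|\le\big|\log|y|\big|$. Also $\frac2\ga|\log\la|=\ga+o(1)$. Using \eqref{first} if $r_i<\la\ga^{20}$ and \eqref{fine} otherwise, we obtain
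\begin{equation}\label{own}
\ga_i-\frac1{2\pi}\int_{C_i}\log_+\frac s{|x-x_i|}\,f\,dx=\frac2{\ga_i}|\log s|+o(1).
\end{equation}
This holds uniformly for $\la_i\le s\le r_i$, and for $\la_i\le s\le\rho$ when $r_i\ge\la_i\ga_i^{20}$.

\subsection{Interaction of the bubbles}
Call $i$ \emph{good} if $\log(\rho/d_i)=o(|\ga_i|)$, and \emph{bad} if $\log(\rho/d_i)\gtrsim|\ga_i|$. Along a subsequence each index is one or the other. Let $4\varrho$ be the least $d_i$ among bad indices, or $\rho$ if there are none.

\begin{lem}\label{neck}
Outside the cores, $u(x)^2<(2-c)|\log d(x)|$ whenever $d(x)<\varrho$. For all $i$,
\begin{equation}\label{line}
\bar u(x_i,s)=\frac2{\ga_i}|\log s|+o(1)\quad\mbox{uniformly for }\la_i\le s\le\varrho.
\end{equation}
\end{lem}
\begin{proof}[Proof of Lemma \ref{neck}]
For $s\le r_i$, \eqref{line} follows from \eqref{green} and \eqref{own}. If $r_i<\varrho$, then $r_i=\la_i\e^{c\ga_i^2}$: this follows from \eqref{deep} if $i$ is good, and from $d_i\ge4\varrho$ if $i$ is bad.

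Let $r_i<s\le\varrho$, and assume that the first assertion holds where $d(x)<s$. We compute $\bar u(x_i,s)$ by \eqref{green}. The core $C_i$ is accounted for by \eqref{own}, and $h$ contributes $o(1)$. Outside the cores $|f|\le d(x)^{-2+c/2}$, which contributes $O(s^{c/2})$. If another core $C_j$ meets $B(x_i,s)$, then $d_j\le4s/3<4\varrho$, so $j$ is good. Since $|x-x_i|\ge d_j/2$ on $C_j$, it contributes at most $C|\ga_j|^{-1}\log(2\rho/d_j)=o(1)$. So \eqref{line} holds at $s$.

Now suppose that the first assertion fails, and take a point $x$ where it fails with $s=d(x)=|x-x_i|$ minimal. By the above and Lemma \ref{osc}, $u(x)=\frac2{\ga_i}|\log s|+o(1)$. But $|\log s|\le|\log r_i|=(\frac12-c+o(1))\ga_i^2$. Hence $u(x)^2\le(2-4c+o(1))|\log s|$, a contradiction.
\end{proof}

\begin{lem}\label{nobad}
All indices are good.
\end{lem}
\begin{proof}[Proof of Lemma \ref{nobad}]
Let $i$ be bad with $d_i=4\varrho$, and say $\ga=\ga_i>0$. Then $\log(\rho/\varrho)\gtrsim\ga$, so $\beta:=\frac2\ga|\log\varrho|$ satisfies $1\lesssim\beta\le\ga+o(1)$. Let $B^*=B(x_i,\varrho\ga^6)$. We apply Lemma \ref{osc} $O(\log\ga)$ times, each time with error $O(\ga^{-1/2})$. With \eqref{line} this gives
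$$\bar u(x,r)=\beta+o(1)\quad\mbox{for }x\in2B^*,\ \varrho/2\le r\le\varrho\ga^6.$$
Let $x_j\in2B^*$. Then $\bar u(x_j,\varrho)=\frac2{\ga_j}|\log\varrho|+o(1)$. Indeed, this is \eqref{line} if $\la_j\le\varrho$. Otherwise it follows from \eqref{bub}, because $\varrho<\la_j\le2\varrho\ga^6$ and $\ga_j^2\gtrsim\ga$. Comparing the two formulas, we get $\ga_j\sim\ga$. By \eqref{bub}, \eqref{line} and Lemma \ref{osc}, it follows that
$$u(x)\sim\min\Big\{\ga,\frac2\ga|\log d(x)|\Big\}\quad\mbox{uniformly on }B^*.$$
Fix a small $\eps>0$. On the part of $B^*$ where $u\le(1-\eps)\ga$ we thus have $u^2\le(2-\eps)|\log d(x)|$, so the integrals of $f$, $uf$ and $F$ over that part are exponentially small in $\ga$. On the rest, $|u/\ga-1|\le\eps$. Hence \eqref{same} holds in $L^1(B^*)$.

Averaging with respect to $\log r$ and using \eqref{mass}, we find $r\in[\varrho\ga,\varrho\ga^2]$ with
$$\int_{B^*\setminus B(x_i,r)}\frac{r\,uf}{|x-x_i|}\lesssim\frac1{\log\ga}.$$
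Outside $B^*$ we have $r/|x-x_i|\le\ga^{-4}$. So Lemma \ref{poh} applies and gives $\lim\int_{B(x_i,r)}uf\le4\pi$. This is impossible, since $B(x_i,r)$ contains two cores.
\end{proof}

\begin{proof}[Proof of Proposition \ref{ell}]
Now $\varrho=\rho/4$. Lemma \ref{osc} and the weak convergence of $u(\rho\cdot)-b$ show that $u=b+o(1)$ wherever $d(x)\gtrsim\rho$. Taking $s=\varrho$ in \eqref{line} gives \eqref{match}. This proves 1).

Since $\theta<1$, Lemma \ref{neck} and 1) show that the integrals of $|f|$, $uf$ and $F$ outside the cores are bounded by a positive power of $\rho$. With \eqref{first}, this gives the limit of $uf\,dx$. For $\chi\in\mathcal C_c^\infty$, testing the equation with $(u-b)\chi(x/\rho)$ yields
$$\int\chi(x/\rho)|\nabla u|^2=\int\chi(x/\rho)(u-b)f+o(1)=4\pi\sum_i\chi(y_i)\Big(1-\frac b{\ga_i}\Big)+o(1).$$
By \eqref{match}, $b/\ga_i=b^2/(2L)+o(1)\to\theta$. This proves 2).

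Under the assumptions of 3), we may apply all the above at the scale $\rho L$, where $\theta$ has the same value by \eqref{cap}. By \eqref{match}, all heights found at that scale are equivalent to $\ga=2L/b$, and $\ga^2\sim2L/\theta$. So \eqref{same} holds in $L^1(B_{R\rho L})$ for each $R$. The cores have radius $o(\rho)$. Take $x_0=0$ and $r=R_0\rho$, with $R_0$ so large that $B_{r/2}$ contains every bubble at distance $O(\rho)$ from the origin. Then $\ga I\to0$, and Lemma \ref{poh}, used at the scale $\rho L$, gives $4\pi n\le4\pi$.
\end{proof}

\subsection{The radial case}
\begin{lem}\label{rad}
In Proposition \ref{ell}, let $u$ be radial and $\theta=0$. Then $n\le1$. If $n=1$ and $\ga=u(0)>0$, then
\begin{align*}
\frac1{4\pi}\int_{B_\rho}f&=\ga^{-1}+(1+o(1))\ga^{-3}+o(\rho^{c/3}),\quad\mbox{and likewise for }|f|,\\
\frac1{4\pi}\int_{B_\rho}f\log\frac1{|x|^2}&=\ga+\ga^{-1}\log\frac{\e\ga^2}4+o(\ga^{-1})+o(\rho^{c/3}).
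\end{align*}
\end{lem}
\begin{proof}[Proof of Lemma \ref{rad}]
If $|x_i|/\la_i\to\infty$, the rotations of the bubble contradict \eqref{mass}. So $x_i=O(\la_i)$, and then $x_i=o(\la_i)$ by \eqref{bub} and symmetry. Hence $n\le1$ and we may take $x_1=0$. The formulas follow from Lemma \ref{neck}, \eqref{first}, \eqref{fine} and $\log\la^{-2}=\ga^2+\log(\ga^2/4)$.
\end{proof}

\begin{lem}\label{ode}
Let $\phi_\ga$ be the radial solution of $-\Delta\phi=f(\phi)$ with $\phi_\ga(0)=\ga$, and fix $r_0>0$. Let $\la=2\ga^{-1}\e^{-\ga^2/2}$ and $r_\ga=\la\e^{\ga^2/8}$. As $\ga\to+\infty$, $\phi_\ga$ satisfies \eqref{decay} on $[0,r_\ga]$. On $[r_\ga,r_0]$, for some $a\sim1/\ga$,
$$\phi_\ga(r)=-2a\log(\ga r)+O(1/\ga),\qquad r\phi_\ga'(r)\sim-2/\ga.$$
\end{lem}
\begin{proof}[Proof of Lemma \ref{ode}]
Here \eqref{bub} follows from continuous dependence for the ODE. The argument of \S\ref{core} applies with no oscillation term, and with the exact identity $8\pi\int_{B_r}F-(\int_{B_r}f)^2=8\pi^2r^2F(\phi_\ga(r))$ in place of \eqref{poh1}. It gives \eqref{decay} and \eqref{fine}, hence both formulas at $r_\ga$, with $r_\ga\phi_\ga'(r_\ga)=-2a$. While the first formula holds, $|f(\phi_\ga)|\le r^{-7/4}$ for $r\le\ga^{-20}$ and $|f(\phi_\ga)|\le\ga^{-5/2}$ for $r\ge\ga^{-20}$. The effect of this source on $\phi_\ga$ and $r\phi_\ga'$ is $O(\ga^{-2})$, so both formulas persist up to $r_0$.
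\end{proof}

\section{Soliton resolution: proof of Theorem \ref{Res}}
\subsection{The potential energy}
We first show that the potential energy cannot concentrate unless a definite amount of energy is dissipated.

\begin{lem}\label{pot}
Given $M,\eta>0$, there is $\eps_0>0$ with the following property. Let $u$ be a solution with $\|u\|_{H^1}^2+\int F(u)\le M$ on $[t_0,t]$, where $0<t-t_0\le\eps_0$ and $D(t_0,t)\le\eps_0$. Then
$$\int F(u(t))\le\int F(u(t_0))+\eta,\qquad\int_{|u(t)|\ge K_*}F(u(t))\le\eta,$$
where $K_*$ depends only on $M$, $\eta$ and $t-t_0$.
\end{lem}
\begin{proof}[Proof of Lemma \ref{pot}]
Implicit constants depend only on $M$. We fix a large integer $m$ and then take $\eps_0$ small. Let $v=u(t)$, $D=D(t_0,t)$, and
$$K_j=\sqrt{jm},\qquad\rho_j^2=K_j^{-2}\e^{-(j+2)m},\qquad S_j=\{K_j\le|v|<K_{j+1}\}.$$
Let $j_0$ be the least $j$ with $2\rho_j^2\le t-t_0$; it is large. For $j\ge j_0$ define
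$$p_j=\int_{S_{j+1}}F(v),\qquad\pi_j=\e^{jm}\big|\{|v|\ge K_j\}\big|,\qquad E_j=\int_{S_j}(\mathcal M|\nabla v|)^2,$$
where $\mathcal M$ is the Hardy-Littlewood maximal operator. Then $\sum\pi_j+\sum E_j\lesssim1$. By \eqref{hardy} there are $\sigma_j\in[\rho_j^2,2\rho_j^2]$ such that $\delta_j=2\rho_jg_t(\sigma_j)$ satisfies $\sum\delta_j^2\lesssim D$. We may assume $\e^m\delta_j\le1$.

{\sf Claim:}
\begin{equation}\label{level}
p_j\lesssim\frac1{jm}+\frac{E_j}m+\delta_j^2+\e^m\delta_j\sqrt{\pi_j}.
\end{equation}
Write $K=K_j$, $\rho=\rho_j$, $w=u(t-\sigma_j)$ and $\dot w=\partial_tu(t-\sigma_j)$. Then $\|w-v\|_2\le\rho\delta_j$ and $\rho\|\dot w\|_2\le\delta_j$. Let $P$ be convolution with a nonnegative radial mollifier supported in $B_\rho$. Let $\psi$ equal $0$ where $|v|\le K_j$, equal $1$ where $|v|\ge K_{j+1}$, and be affine in $|v|$ in between. Set $\varphi=P\psi$. Then $\nabla\psi$ vanishes outside $S_j$, and $\|\nabla\psi\|_2\lesssim K\sqrt{E_j}/m$.

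On $S_{j+1}$ we have $F(v)\le(K\rho)^{-2}$. The part of $S_{j+1}$ where $\varphi<\frac12$ has measure at most $4\|\psi-P\psi\|_2^2\lesssim(K\rho)^2E_j/m^2$. The part where $|w-v|>1/K$ has measure at most $(K\rho)^2\delta_j^2$. On the rest, $K^2F(v)\lesssim\varphi wf(w)$. So
\begin{equation}\label{lev1}
p_j\lesssim K^{-2}\int\varphi\,wf(w)+E_j/m^2+\delta_j^2.
\end{equation}
By the equation,
$$\int\varphi\,wf(w)=\int\varphi|\nabla w|^2+\int P(w\nabla w)\cdot\nabla\psi+\int\varphi w\dot w.$$
The first term is at most $M$.

For the second, write $P(w\nabla w)=Pw\,\nabla Pw+R$. Poincar\'e's inequality gives $|R(x)|\lesssim\rho^{-1}\int_{B(x,\rho)}|\nabla w|^2$, hence $\|R\|_2\lesssim1$. Jensen's inequality gives $\e^{(Pw)^2}\lesssim\rho^{-2}$, hence $|Pw|\le2K$. Finally $\|\nabla Pw\|_{L^2(S_j)}\lesssim\sqrt{E_j}+\delta_j$. So the second term is bounded by a constant times
$$\frac Km\sqrt{E_j}\,\big(K\sqrt{E_j}+K\delta_j+1\big)\lesssim K^2\Big(\frac{E_j}m+\delta_j^2\Big)+1.$$

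For the third, use $(|v|-K)_+^2\le K^{-2}\e^{v^2-K^2}$ on $\{|v|\ge K\}$ to get
$$\|\varphi w\|_2\le\|w-v\|_2+K\|\psi\|_2+\|(|v|-K)_+\|_2\lesssim\rho\big(\delta_j+\e^mK^2\sqrt{\pi_j}+\e^m\big).$$
So the third term is $O(1+K^2\e^m\delta_j\sqrt{\pi_j})$. Inserting these bounds in \eqref{lev1} proves the claim.

The series $\sum1/j$ diverges, but only a few ranges of $j$ matter. Call $j$ \emph{active} if $p_j>\e^{-jm/2}$. Then $|\{|v|\ge K_j\}|\ge\e^{-2K_j^2}$, while $|\{|v|>K_j/2\}|\le1$. Schwarz symmetrization and \eqref{cap} give
$$\int_{K_j/2<|v|<K_j}|\nabla v|^2\ge\frac\pi2.$$
Hence the active $K_j$ lie in $O(1)$ dyadic intervals, and $\sum_{\rm active}1/j\lesssim1$. With $K_*=K_{j_0+1}$, summing \eqref{level} over active indices gives
$$\int_{|v|\ge K_*}F(v)\lesssim\frac1m+D+\e^m\sqrt D+\e^{-j_0m/2}.$$
This is at most $\eta/2$ for suitable $m$ and $\eps_0$.

The function $\sqrt{F(\min\{|\cdot|,K_*\})}$ has Lipschitz constant $\lesssim\rho_{j_0-1}^{-1}\lesssim(t-t_0)^{-1/2}$, and $\|v-u(t_0)\|_2^2\le(t-t_0)D$. Therefore
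$$\Big(\int_{|v|<K_*}F(v)\Big)^{1/2}\le\Big(\int F(u(t_0))\Big)^{1/2}+C\sqrt D,$$
which completes the proof.
\end{proof}

For the rest of this section $u$ is as in Theorem \ref{Res}.

\begin{lem}\label{bdd}
We have $D(0,T)<\infty$, $\sup_t\big(\|u(t)\|_{H^1}^2+\int F(u(t))\big)<\infty$, and
\begin{equation}\label{ui}
\lim_{K\to\infty}\limsup_{t\to T}\int_{|u(t)|\ge K}F(u(t))=0.
\end{equation}
\end{lem}
\begin{proof}[Proof of Lemma \ref{bdd}]
By Lemma \ref{pot}, \eqref{ui} follows from the first two bounds. We have $\frac d{dt}\|u\|_2^2\ge-4J(u)$. If $T=\infty$ this forces $J\ge0$, and both bounds follow.

Let $T<\infty$, and let $u(t_k)$ be bounded in $H^1$, with $t_k\to T$. Suppose that $J\to-\infty$. Then $\|u\|_2$ is eventually increasing, hence bounded. Along a subsequence,
\begin{equation}\label{tail}
\limsup_k\|(|u(t_k)|-K)_+\|_2^2\le C\e^{-8K^2}\quad\mbox{for all }K\ge1.
\end{equation}
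To see this, tile the plane by unit squares $Q$. If $\|v\|_{H^1(Q)}$ is small, then $\int_Qv^2\e^{8v^2}\lesssim\|v\|_{H^1(Q)}^2$ by Proposition \ref{MT}. The number of remaining squares is bounded. On each of them, after translation, $u(t_k)$ converges in $L^2$ to some $v\in H^1(Q)$, for which $\int_Qv^2\e^{8v^2}<\infty$. This gives \eqref{tail}.

Since $(|u|-K)_+|f(u)|\ge2F(u)$ for $|u|\ge K+1$,
$$\frac14\frac d{dt}\|(|u|-K)_+\|_2^2\ge-J(u)-\int_{|u|\le K+1}F(u).$$
Given $t$ near $T$, let $\tau=T-t$ and choose $K$ with $\e^{-8K^2}=\tau$. Integrating over $[t,t_k]$ and using \eqref{tail}, we get
\begin{equation}\label{Jb}
|J(u(t))|\le C+\sup_{t<t'<T}\int_{|u(t')|\le K+1}F(u(t')).
\end{equation}
The $L^2$ bound now gives $|J|\lesssim\tau^{-1/4}$. Summing over dyadic time intervals, $\int_t^T\|\partial_tu\|_2\lesssim\tau^{3/8}$. So $u(t)$ has a limit $u^*$ in $L^2$, and $u^*\in H^1$. The integral in \eqref{Jb} is then at most $2\int F(u^*)+C\tau^{-1/4}\|u(t')-u^*\|_2^2$, which is bounded. This contradiction shows that $D(0,T)<\infty$.

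Thus $|J(u(t))|$, $\|u(t)\|_2^2$ and $\int F(u(t_k))$ are bounded by some $M_0$. Apply Lemma \ref{pot} with $M=6M_0+4$, $\eta=1$ and $t_0=t_k$, for large $k$. As long as $\|u\|_{H^1}^2+\int F(u)=\|u\|_2^2+2J+3\int F(u)$ is at most $M$, it is at most $M-1$. So it stays below $M$ up to time $T$.
\end{proof}

\subsection{The energy at every scale}
Fix an arbitrary sequence $t_k\to T$ and let $u_k=u(t_k)$. To centers $x_k$ and radii $\rho_k\to0$ we associate, along a subsequence, a \emph{parameter} and a \emph{limit measure}:
$$\theta=\lim\frac{\bar u_k(x_k,\rho_k)^2}{2|\log\rho_k|},\qquad\lim\rho_k^2|\nabla u_k(x_k+\rho_ky)|^2dy\quad\mbox{(vague limit)}.$$

\begin{lem}\label{quant}
If $\theta<1$, the limit measure has the form $4\pi(1-\theta)\sum_{i=1}^n\delta_{y_i}$. If $0<\theta<1$, then $n\le1$.
\end{lem}
\begin{proof}[Proof of Lemma \ref{quant}]
By \eqref{hardy} there is $\sigma\in[\rho_k^2,2\rho_k^2]$ with $\rho_kg_{t_k}(\sigma)\to0$. As in \cite{St,JLS}, we compare the two times by the local energy identity. By \eqref{trace}, \eqref{loc} and \eqref{ui}, the functions $u(t_k-\sigma)$ have the same parameter and limit measure as $u_k$. Proposition \ref{ell} applies to them and gives the first assertion.

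Let $\theta>0$, $L=|\log\rho_k|$, and fix a small $\eps>0$. As $r$ runs over $[\rho_k,\rho_k^{1-\eps}]$, the logarithm of $\sigma=r^2L$ runs over an interval of length $2\eps L$. By \eqref{hardy}, $\sigma g_{t_k}(\sigma)^2=o(1/L)$ for one such $r$. This says that
$$rL\,g_{t_k}(\sigma)=r^{-1}\sigma g_{t_k}(\sigma)\to0.$$
So $u_k$ and $u(t_k-\sigma)$ again have the same parameter $\theta'$ and the same limit measure at the scale $r$. By \eqref{cap}, $\theta'=\theta+O(\sqrt\eps)\in(0,1)$. Now part 3) of Proposition \ref{ell} applies, and the total mass at the scale $r$ is at most $4\pi(1-\theta')$. Since $r\ge\rho_k$, we get $n(1-\theta)\le1-\theta'$. For small $\eps$ this gives $n\le1$.
\end{proof}

\begin{lem}\label{moser}
Suppose that $(z_k,\rho_k)$ has parameter $0$, and that its limit measure equals $4\pi n\delta_0$ on $B_3$, with $n\ge1$. Along a subsequence there are $n$ disjoint discs $B(\xi_i,R_i)\subset B(z_k,2\rho_k)$ and heights $\ga_i$, depending on $k$, such that
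\begin{equation}\label{proj}
|\log R_i|=o(\ga_i^2),\qquad\int\nabla u_k\cdot\nabla\m_{\ga_i}(\cdot-\xi_i)\to4\pi.
\end{equation}
\end{lem}
\begin{proof}[Proof of Lemma \ref{moser}]
We first find, by induction on $n$, disjoint discs $B(\xi_i,R_i)$ of parameter $0$ and radii $r_i<R_i$ such that $(\xi_i,r_i)$ has parameter $1$.

Let $0<\eta<4\pi$. Among the discs in $B(z_k,2\rho_k)$ on which $\int|\nabla u_k|^2\ge4\pi n-\eta$, let $B(x_k,s_k)$ have the least radius. Then $s_k+|x_k-z_k|=o(\rho_k)$. Let $\theta$ be its parameter and $\mu\ge4\pi n-\eta$ the total mass of its limit measure. Apply \eqref{cap} between the radii $Rs_k$ and $\rho_k$, and let $R\to\infty$. This gives
$$4\pi\theta\le4\pi n-\mu\le\eta.$$
So $\theta<1$ and Lemma \ref{quant} applies. By minimality, no atom has mass greater than $4\pi n-\eta$. There are two cases.

If $\theta=0$, then $\mu=4\pi n$ and there are at least two distinct atoms. So $n\ge2$, and we apply the induction hypothesis at each atom, with radius a small multiple of $s_k$.

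If $\theta>0$, there is a single atom, and $4\pi(1-\theta)=\mu=4\pi n-\eta$. So $n=1$ and $\theta=\eta/4\pi$.

Thus the first case occurs if $n\ge2$, and the second occurs for every $\eta$ if $n=1$. In the latter situation we let $\eta\to4\pi$ along a diagonal sequence and take $(\xi_1,r_1,R_1)=(x_k,s_k,\rho_k)$. This completes the induction.

By \eqref{cap}, the Dirichlet integral on $B(\xi_i,R_i)$ is at least $(4\pi-o(1))|\log r_i|/\log(R_i/r_i)$. The total is at most $4\pi n+o(1)$, so $|\log R_i|=o(|\log r_i|)$. Let $\ga_i=\pm\sqrt{2|\log r_i|}$, with the sign of $\bar u_k(\xi_i,r_i)$. The part of $\nabla\m_{\ga_i}(\cdot-\xi_i)$ outside $B(\xi_i,R_i)$ tends to $0$ in $L^2$. The rest contributes $\frac{4\pi}{\ga_i}(\bar u_k(\xi_i,r_i)-\bar u_k(\xi_i,R_i))\to4\pi$ to the integral in \eqref{proj}.
\end{proof}

\subsection{End of the proof of Theorem \ref{Res}}
{\sf The case $T<\infty$.} By Lemma \ref{bdd}, $u(t)\to u^*$ in $L^2$ and weakly in $H^1$, and $F(u(t))\to F(u^*)$ in $L^1$. By \eqref{loc}, $\int\chi|\nabla u(t)|^2$ converges, uniformly for $\chi$ in bounded subsets of $W^{1,\infty}$. So $|\nabla u(t)|^2dx$ converges to a measure $\nu$, with no loss of mass at infinity. Let $S$ be the finite set of atoms of $\nu$ of mass at least $1/10$.

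Near a point outside $S$, or near infinity, there is a cutoff $\chi$ with $\limsup\|\nabla(\chi(u(t)-u^*))\|_2^2\le1/5$. By Proposition \ref{MT}, $f(u(t))$ is bounded in $L^4$ where $\chi=1$. By parabolic regularity, $u$ is bounded and smooth up to time $T$ away from $S$. Hence $\nu=|\nabla u^*|^2dx+\sum_{z\in S}\nu_z\delta_z$. The set $S$ is not empty, for otherwise $u(t)\to u^*$ in $H^1$ and the solution could be continued.

Let $z\in S$ and $\rho_k=\sqrt{T-t_k}$. Then $\int_{t_k}^T\|\partial_tu\|_2=o(\rho_k)$. By \eqref{trace} and \eqref{small}, $(z,\rho_k)$ has parameter $0$. By \eqref{loc}, its limit measure is $\nu_z\delta_0$. So $\nu_z=4\pi n_z$ for an integer $n_z$, by Lemma \ref{quant}. With $n=\sum n_z$,
\begin{equation}\label{tot}
\|\nabla(u(t)-u^*)\|_2^2\to4\pi n,\qquad J(u(t))\to J(u^*)+2\pi n.
\end{equation}
Lemma \ref{moser} provides $n$ Moser functions. Their gradients are asymptotically orthogonal and tend weakly to $0$. Expanding the square and using \eqref{proj} and \eqref{tot}, we obtain \eqref{dec} along a subsequence of $(t_k)$. Moreover $n_z$ of the centers tend to $z$, and $|\log(T-t_k)|=o(\ga_i^2)$ because $R_i\le2\rho_k$.

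The sequence $(t_k)$ was arbitrary, and $u^*$, $S$ and the $n_z$ do not depend on it. For each $t$, choose parameters that minimize, up to an error $o(1)$, the sum of the quantities asserted to tend to zero. This gives the statement as $t\to T$.

It remains to estimate the $L^\infty$ norm. Let $\Gamma=\max|\ga_i(t)|$ and $t'\in[t-\e^{-\Gamma^2},t]$. We have
$$\int\nabla v\cdot\nabla\m_\ga(\cdot-\xi)=\frac{4\pi}\ga\big(\bar v(\xi,\e^{-\ga^2/2})-\bar v(\xi,1)\big).$$
For $v=u(t')-u(t)$ and $\ga=\ga_i(t)$ this tends to $0$, by \eqref{trace}. By \eqref{tot}, then, \eqref{dec} holds at time $t'$ with the parameters of time $t$. Proposition \ref{MT} gives $\|f(u(t'))\|_4\le\e^{C\Gamma^2}$, and Duhamel's formula gives $\|\nabla u(t)\|_\infty\le\e^{C\Gamma^2}$. Comparing point values with means on circles of radius $\e^{-C\Gamma^2}$ and using \eqref{small}, we find
\begin{equation}\label{sup}
\Big\|u(t)-\sum_i\m_{\ga_i(t)}(\cdot-\xi_i(t))\Big\|_\infty=o(\Gamma).
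\end{equation}
At any point, all the bubbles except the nearest one are $o(\Gamma)$, by \eqref{dec}. So $\|u(t)\|_\infty\sim\Gamma$.

\medskip
{\sf The case $T=\infty$.} Choose $s_k\in[t_k-1,t_k]$ with $\|\partial_tu(s_k)\|_2\to0$, and let $v_k=u(s_k)$. Then $\int v_kf(v_k)=\|\nabla v_k\|_2^2+o(1)$ is bounded. So every weak limit of translates of $v_k$ is a stationary solution in $H^1$, hence zero. It follows that $\|v_k\|_4+\|u_k\|_4\to0$. By \eqref{ui}, both $\|\nabla v_k\|_2^2$ and $\|\nabla u_k\|_2^2$ tend to $2J_\infty$, where $J_\infty=\lim J(u(t))$.

Let $\rho_k\to0$ so slowly that $\|v_k\|_4+\int_{t_k-1}^{t_k}\|\partial_tu\|_2=o(\rho_k)$. Proposition \ref{ell} applies to $v_k$ at this scale around any sequence of centers, with $b_k\to0$. Select successively centers at mutual distances $\gg\rho_k$ around which there is a bubble. Each one takes at least $4\pi$ of the Dirichlet integral, so the process stops, with $n$ bubbles in all. By part 1) of that proposition, $v_k\to0$ uniformly at distance $\ge\rho_k$ from the bubbles. The integral of $v_kf(v_k)$ over that region is $O(\|v_k\|_4^4)$. Hence $2J_\infty=4\pi n$, and \eqref{tot} holds with $u^*=0$. By \eqref{loc} and \eqref{trace}, $u_k$ has the same parameters and limit measures as $v_k$. We apply Lemma \ref{moser} at each atom and conclude as before. \qed

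\section{Type II blow-up: proof of Theorem \ref{Ex}}
\subsection{Existence}
We place a positive bubble on a negative background. A mountain pass argument prevents the bubble from losing its energy, while \eqref{match} prevents it from surviving.

Let $\eps_0$ be given by Lemma \ref{pot} for the pair $(200,1)$, and fix $0<\eta<\min\{\eps_0/2,1/10\}$. By Proposition \ref{MT} there is $\delta\in(0,1)$ such that
\begin{equation}\label{barrier}
\|v\|_2<\delta\ \mbox{ and }\ \|\nabla v\|_2^2=4\pi-\eta\quad\Longrightarrow\quad J(v)>2\pi-\eta.
\end{equation}
Fix a radial $\psi\in\mathcal C_c^\infty$ with $0\le\psi\le1/4$, equal to a constant $\psi_0>0$ on $B_1$, and with $\|\psi\|_2<\delta/4$ and $\|\nabla\psi\|_2^2<\eta/4$. Fix $t_1\le\eps_0$ such that $\sqrt{3\eta t_1}<\delta/2$, and such that the solution of $y'=f(y)$, $y(0)=-1/2$, stays above $-1$ on $[0,t_1]$.

For small $\eps>0$, let $u^\sigma$ be the solution with datum
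$$u_0^\sigma=\sigma\,\m_{1/\eps}(\cdot/\eps)-\psi+\zeta_\sigma,\qquad0\le\sigma\le2,$$
where $\sigma\mapsto\zeta_\sigma$ is any continuous path with $\|\zeta_\sigma\|_{H^1\cap L^\infty}\le\eps$. Let $T_\sigma$ be its lifespan and $I_\sigma=[0,\min\{T_\sigma,t_1\})$. By comparison, $u^\sigma\ge-1$ on $I_\sigma$. For small $\eps$ we have $\|u_0^\sigma\|_2<\delta/2$ and $J(u_0^\sigma)\le2\pi+\eta$. Indeed, for $\sigma\le1+\eta/100$ the gradient term obeys this bound, and for larger $\sigma$ we have $\int F(u_0^\sigma)\to\infty$ uniformly as $\eps\to0$.

Let $\Sigma_\pm$ be the set of $\sigma$ for which, at some $t\in I_\sigma$,
$$J(u^\sigma(t))<2\pi-\eta,\qquad\sup_{[0,t]}\|u^\sigma\|_2<\delta,\qquad\pm\big(\|\nabla u^\sigma(t)\|_2^2-4\pi+\eta\big)>0.$$
These sets are open in $[0,2]$, and disjoint by \eqref{barrier}. Also $0\in\Sigma_-$ and $2\in\Sigma_+$. So some $\sigma$ belongs to neither; let $u=u^\sigma$. As long as $D(0,t)\le3\eta$ we have $\|u(t)\|_2<\delta$. If $J$ dropped below $2\pi-\eta$ on $I_\sigma$, then $\sigma$ would therefore lie in $\Sigma_+\cup\Sigma_-$. Hence
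$$2\pi-\eta\le J(u(t))\le2\pi+\eta\quad\mbox{on }I_\sigma.$$
In particular $\int F(u(0))\le9\pi$. By Lemma \ref{pot} and continuity, $\|u\|_{H^1}^2+\int F(u)\le200$ on $I_\sigma$. It remains to show that $T_\sigma<t_1$ when $\eps$ is small.

Suppose not, for a sequence $\eps\to0$ and some paths $\zeta$. By Hardy's inequality, as in \eqref{hardy}, there are times $t=\rho^2\in[\eps,\sqrt\eps]$ with
$$\rho\|\partial_tu(t)\|_2+\rho^{-1}\int_0^t\|\partial_tu\|_2\to0.$$
Then $\|u(t)+\psi\|_2=o(\rho)$. So Proposition \ref{ell} applies to $u(t)$, with $b\to-\psi_0$. There is no negative bubble, since $u\ge-1$, and no positive one, by \eqref{match}. Thus $\int_{B_{2\rho}}|\nabla u(t)|^2\to0$. On the other hand, if $\chi$ is a cutoff between $B_\rho$ and $B_{2\rho}$, \eqref{loc} gives
$$\int\chi\,e(u(t))\ge\int\chi\,e(u(0))-2\eta-o(1)\ge2\pi-4\eta-o(1).$$
This contradiction proves the first assertion of 1). For the second, choose $\zeta_\sigma$ so that $\m_{1/\eps}(\cdot/\eps)$ is replaced by a smooth radially nonincreasing function supported in $B_1$. \qed

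\subsection{Nonnegative solutions}
Suppose that $u\ge0$, $T<\infty$ and $\liminf\|u(t)\|_{H^1}<\infty$. Let $z\in S$, $\tau=T-t$, $s=-\log\tau$, and $w_0(s)=(\e^{\tau\Delta}u(t))(z)$. Then $0<w_0\lesssim\sqrt s$ by the $H^1$ bound, and
$$w_0'(s)=\frac1{4\pi}\int f(u)\,\e^{-|x-z|^2/4\tau}dx\ge0.$$
Since $\int\tau\|\partial_tu\|_2^2\,ds<\infty$, we have $\sqrt\tau\|\partial_tu\|_2\to0$ as $s\to\infty$ outside a set of finite measure. Along any sequence of such times, Proposition \ref{ell} applies around $z$ with $\rho=\sqrt\tau$. It gives a bubble with $y_1=0$, and $s/\ga_1=b+o(1)=w_0+o(1)$. By \eqref{first},
$$w_0'\ge(1-o(1))/\ga_1=(1-o(1))\,w_0/s.$$
Integrating, $w_0\gtrsim s^{3/4}$, a contradiction. This proves 2). \qed

\section{The blow-up rate: proof of Theorem \ref{Rate}}
Let $u$ be a radial type II solution. Then $S=\{0\}$, and $n=1$ by Lemma \ref{rad} and the proof of Lemma \ref{quant}. Since $u$ is even, \eqref{sup} gives $\m_{\ga_1}(2\xi_1)\sim\ga_1$. So we may take $\xi_1=0$ and $\ga_1=u(t,0)$ in both \eqref{dec} and \eqref{sup}. Changing the sign of $u$ if necessary, we assume $u(t,0)\to+\infty$.

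By Theorem \ref{back}, $u^*\ne0$. A point has zero capacity, so $u^*$ cannot be stationary on $\R^2\setminus\{0\}$. Hence $\partial_tu(T,r)\ne0$ for some $r>0$. Proposition \ref{zero}, applied to $\partial_tu$, shows that $u(t,0)$ is increasing near $T$. Set
$$\tau=T-t,\qquad s=-\log\tau,\qquad a(s)=\frac1{u(t,0)},\qquad A(s)=\frac{a(s)}{\sqrt\tau},\qquad\kappa^2=4\e^{-1-c_E}.$$
Then $a$ is decreasing for $s\ge s_0$, and $sa^2\to0$ by Theorem \ref{Res}. The law \eqref{law} says that $A\to\kappa$.

\subsection{The reduced equations}
We use similarity variables \cite{GK}. The function $w(s,y)=u(t,\sqrt\tau y)$ solves
$$\partial_sw=\cL w+\tau f(w),\qquad\cL=\Delta-\tfrac12y\cdot\nabla.$$
Let $\langle\cdot,\cdot\rangle$ be the scalar product with weight $G(y)=\frac1{4\pi}\e^{-|y|^2/4}$. Let $\ell_j$, $j\ge0$, be the Laguerre polynomials evaluated at $|y|^2/4$. They form an orthonormal basis of radial functions, with $\cL\ell_j=-j\ell_j$, $\ell_j(0)=1$ and $|\ell_j|\le\e^{|y|^2/8}$. Put $\mu_j=j-\frac12$ and
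$$\Phi=\sum_{j\ge0}\frac{\ell_j}{\mu_j}=-2\sqrt\pi\,\Psi\big(-\tfrac12,1;\tfrac{|y|^2}4\big),$$
where $\Psi$ is Tricomi's function. Then $\langle(\cL+\frac12)v,\Phi\rangle=-v(0)$, and $\Phi=O(|y|)$ at infinity. Near the origin,
$$\Phi(y)=\log|y|^{-2}+\log16-2-c_E+O(|y|).$$
The constant can be read off from $\sum_{j\ge1}\ell_j/j=-\log(|y|^2/4)-c_E$ and $\sum_{j\ge1}(1/\mu_j-1/j)=\log4$.

Let $w_j=\langle w,\ell_j\rangle$ and $Y=\langle w,\Phi\rangle=\sum w_j/\mu_j$. We denote by $\cR$ any function with $\|\cR\|_{L^{3/2}(s,s+1)}=O(\e^{-\beta s})$ for every $\beta<1$.

\begin{lem}\label{red}
For each fixed $j$,
\begin{gather}
w_j'+jw_j=a+O(a^3)+\cR,\qquad\sup_i|w_i'+iw_i|\le2a+\cR,\label{modes}\\
Y'+\tfrac12Y=a\log(\kappa^2/A^2)+o(a)+\cR.\label{Y}
\end{gather}
\end{lem}
\begin{proof}[Proof of Lemma \ref{red}]
We have the exact identities
$$w_j'+jw_j=\int f(u)\,(\ell_jG)\Big(\frac x{\sqrt\tau}\Big)dx,\qquad Y'+\frac Y2=-\frac1a+\int f(u)\,(\Phi G)\Big(\frac x{\sqrt\tau}\Big)dx.$$
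Let $\rho=\tau^N$, with $N=3/c$ and $c$ as in \eqref{deep} for $\theta=0$. By \eqref{dec}, \eqref{small} and $sa^2\to0$, we have $|u|=o(\sqrt s)$ for $|x|\ge\rho$. So this region contributes $\tau^{1-o(1)}$ to the integrals, uniformly in $j$. Moreover, the scale $\rho$ has parameter $0$, and $\int_{B_\rho}|\nabla u|^2\to4\pi$.

At times when $\|\partial_tu\|_2\le\tau^{1-N}$, Lemma \ref{rad} applies with $n=1$. It gives \eqref{modes}, and
$$Y'+\frac Y2=a\log\frac\e{4a^2}+(a+O(a^3))(\log\tau+\log16-2-c_E)+o(a)+O(\tau^{1-o(1)}).$$
This is \eqref{Y}, because $sa^3=o(a)$.

At the other times, $\int uf(u)\lesssim1+\|\partial_tu\|_2$ and $\partial_sw=\tau\partial_tu-\frac12y\cdot\nabla w$ show that all the terms in \eqref{modes} and \eqref{Y} are $O(\|\partial_tu\|_2)$. The integral of $\|\partial_tu\|_2^{3/2}$ over such times in $[s,s+1]$ is at most $C\tau^{-1}\tau^{(N-1)/2}D(0,T)$. As $N\ge24$, these terms can be included in $\cR$.
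\end{proof}

\begin{lem}\label{Abd}
The function $A$ is bounded, and $w_0=O(\e^{-s/2})$. If $A\to0$, then $a=O(\e^{-\beta s})$ for every $\beta<1$.
\end{lem}
\begin{proof}[Proof of Lemma \ref{Abd}]
Fix $\beta\in(\frac12,1)$ and let $Z=Y+2w_0=\sum_{j\ge1}w_j/\mu_j$. The kernel $\sum_{j\ge1}\e^{-j\sigma}/\mu_j$ has a logarithmic singularity at $0$ and is $O(\e^{-\sigma})$ at infinity. By \eqref{modes} and the monotonicity of $a$,
\begin{equation}\label{Z}
|Z(s)|\lesssim\int_{s_0}^s\e^{-(s-s')}a(s')\,ds'+\e^{-\beta s}=o(1).
\end{equation}
Equation \eqref{Y}, with \eqref{modes} for $j=0$, becomes
\begin{equation}\label{star}
a\,(\log A^2+O(1))=w_0-Z'-\tfrac12Z+\cR.
\end{equation}
Here $a\log A^2=as+o(1)$, while $sw_0'=as+o(1)+\cR$. Hence $(w_0/s)'=s^{-2}(o(1)-Z'+\cR)$. We integrate from $s$ to $\infty$, using $w_0=O(\sqrt s)$ and integrating $Z'$ by parts. This gives $w_0\to0$, and so
\begin{equation}\label{w0}
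w_0(s)=-(1+o(1))\int_s^\infty a+O(\e^{-\beta s}).
\end{equation}

Let $s$ be a large time at which $A(s)=\max_{[s_0,s]}A$. Since $a$ decreases, $A\ge\e^{-1/2}A(s)$ on $[s-1,s]$. Integrate \eqref{star} over this interval, using \eqref{Z} and $w_0\le C\e^{-\beta s}$. We get $A(s)(\log A(s)-C)\le CA(s)+C$. So $A$ is bounded, and \eqref{w0} gives the bound on $w_0$.

If $A\to0$, the same integration gives
$$\int_{s-1}^sa\le o(1)\Big(\int_{s-1}^\infty a+\int_{s_0}^s\e^{-(s-s')}a(s')\,ds'+\e^{-\beta s}\Big).$$
For $\eps>0$, let $M_\eps<\infty$ be the supremum of $(\e^{-\beta s}+\eps\e^{-s/2})^{-1}\int_{s-1}^sa$. The last inequality yields $M_\eps\le C+M_\eps/2$, with $C$ independent of $\eps$. Letting $\eps\to0$ completes the proof.
\end{proof}

\subsection{Convergence}
The next result, with Lemma \ref{Abd}, proves the alternative in Theorem \ref{Rate}.

\begin{prop}\label{conv}
The function $A$ converges to $0$ or to $\kappa$.
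\end{prop}
\begin{proof}[Proof of Proposition \ref{conv}]
Extend $A$ by a constant for $s\le s_0$. It is bounded and $A'\le A/2$, so $\int_s^{s+1}|A'|\le C$. Let $W_j$ be the bounded solution on $\R$ of $W_j'+\mu_jW_j=A$. By \eqref{modes} and Lemma \ref{Abd}, $\e^{s/2}w_j-W_j\to0$ for each $j$. By H\"older's inequality, both terms are $O(j^{-1/3})$, uniformly for large $s$. Hence $\e^{s/2}Y-\sum W_j/\mu_j\to0$. Set
$$Q=\sum_{j\ge0}W_j'/\mu_j,\qquad\cN(A)=A\log(\kappa^2/A^2).$$
Then \eqref{Y} shows that
\begin{equation}\label{lim}
\zeta*(Q-\cN(A))(s)\to0\quad\mbox{as }s\to\infty,\mbox{ for every }\zeta\in\mathcal C_c^\infty(\R).
\end{equation}

We first show that $A$ has no jumps in the limit. We have $Q=k*A'+O(1)$, where $k(\sigma)=\sum_{j\ge1}\e^{-\mu_j\sigma}/\mu_j$ for $\sigma>0$ and $k=0$ otherwise. On $(0,\infty)$ this kernel is integrable, decreasing and unbounded. Since $A'\le C$, we get $k*|A'|\le C-Q$. Take $\zeta\ge0$ with integral $1$, supported in $[0,\eps]$. Then \eqref{lim} gives
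$$\limsup_{s\to\infty}\int_s^{s+\eps}|A'|\le C/k(2\eps).$$
Let $A_\eps=\zeta*A$ and $p_j=\zeta*W_j'$. It follows that
$$p_j'+\mu_jp_j=A_\eps',\qquad\sum_jp_j/\mu_j=\cN(A_\eps)+r,$$
where $\limsup_{s\to\infty}(|r|+|A-A_\eps|)\to0$ as $\eps\to0$. Note that $|p_j|\le C_\eps/|\mu_j|$.

This system has an approximate Lyapunov function. Let $V(A)=-\int_0^A\cN$, so that $V(0)=0$ and $V(\kappa)=-\kappa^2/2$, and put
$$\cE=V(A_\eps)+\sum_j\frac{p_j^2}{2\mu_j},\qquad\cD=\sum_jp_j^2.$$
Then $\cE$ is bounded, and
$$\cE'=-\cD+rA_\eps',\qquad|\cE-V(A_\eps)|\le\cD,\qquad|\cN(A_\eps)|\le C\sqrt\cD+|r|.$$
So when $\cD+|r|$ is small, $A_\eps$ is near some $A_*\in\{0,\kappa\}$ and $\cE$ is near $V(A_*)$.

Fix a small $\eta>0$. There is $c_\eta>0$ such that, for small $\eps$ and large $s$, we have $\cD\ge c_\eta$ whenever $\cE$ is at distance at least $\eta$ from $\{V(0),V(\kappa)\}$. Take $\eps$ so small that eventually $|r|+|A-A_\eps|\le\eta$ and $\int_s^{s+1}|rA_\eps'|\le\frac12\min\{\eta,c_\eta\}$. On a time interval of length $l$ on which that distance is at least $\eta$, $\cE$ increases by at most $(\eta-c_\eta l)/2$. So $\cE$ can neither remain in this region forever, nor cross upward an interval of length $\eta$ contained in it. Hence $\cE$ eventually stays within $2\eta$ of a single value $V(A_*)$.

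Then $\int_s^{s+1}\cD\le5\eta$. So every late interval of length $\sqrt\eta$ contains a point where $\cD\le5\sqrt\eta$, and at such a point $A$ is close to $A_*$. Since $A'\le C$, comparing with such points on both sides of a given time shows that $\limsup|A-A_*|$ is arbitrarily small with $\eta$.
\end{proof}

\subsection{Solutions with one sign change}
Assume that $u_0$ is bounded, continuous and changes sign once. We must exclude $A\to0$. As in \cite{MaMe}, we count intersections with stationary solutions.

Choose $r_0>0$ with $u^*(r_0)\ne0$. Choose $t_0$ such that $|u(t,r_0)|$ is bounded away from $0$ on $[t_0,T)$, $u(t_0,0)>0$, and the zeros of $u(t_0)$ in $[0,r_0]$ are simple. By Proposition \ref{zero} this is possible, and there is at most one such zero.

By Lemma \ref{ode}, $\phi_\ga\to0$ in $\mathcal C^1_{loc}((0,r_0])$. Also $\phi_\ga'\to-\infty$ uniformly on the set where $\phi_\ga$ lies in a given compact subset of $(0,\infty)$. So for large $\ga$, $u(t_0)-\phi_\ga$ has at most two zeros in $[0,r_0]$.

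Given $t$ near $T$, take $\ga=u(t,0)/2$. The difference $u-\phi_\ga$ vanishes at $r=0$ at some time in $(t_0,t)$. By Proposition \ref{zero} it has at most one zero at time $t$. It is positive at $r=0$. At $r=\e^{-\ga^2/2}$ it is negative, since there $\phi_\ga\sim\ga$ by \eqref{decay}, while $u\sim\ga/2$ by \eqref{sup}. Hence $u(t)<\phi_\ga$ on $[\e^{-\ga^2/2},r_0]$, and Lemma \ref{ode} gives
$$u(t,r)<0\quad\mbox{for }Ca\le r\le r_0.$$

Suppose that $A\to0$. Since a point has zero capacity, for small $\eps$ the first Dirichlet eigenvalue of $-\cL$ on $\Omega=\{\eps<|y|<1/\eps\}$ is less than $1/4$. For large $s$, $-w$ is a positive supersolution of $\partial_s-\cL$ on $\Omega$. Comparison with the first eigenfunction gives $\langle w,w\rangle^{1/2}\gtrsim\e^{-s/4}$.

On the other hand, the kernel $(\sum_{j\ge1}\e^{-2j\sigma})^{1/2}$ is integrable at $0$ and is $O(\e^{-\sigma})$ at infinity. So \eqref{modes} and Lemma \ref{Abd} give $\int_s^{s+1}\langle w,w\rangle^{1/2}\lesssim\e^{-s/2}$. This contradiction shows that $A\to\kappa$, and Theorem \ref{Rate} is proved. \qed

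\end{document}
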